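# Sharp heat kernel estimates on convex polyhedra, compact symmetric spaces and Weyl chambers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided heat kernel estimates, with the same Gaussian factor on both sides, for Jacobi-type weights on convex polytopes and polyhedral cones. As consequences we determine, up to multiplicative constants, the heat kernel of every compact symmetric space, the Dunkl kernel of every finite reflection group, the invariant Heckman–Opdam heat kernels of every root system, and the Dirichlet heat kernel of every convex polytope. In particular we prove a conjecture of Graczyk and Sawyer. The method is an energy argument along a geodesic and uses no product formulas.

## 1. Introduction

We write $X\asymp Y$ if $X/Y$ lies between two positive constants. Let $\Omega$ be a domain and $\mu$ a measure on it with smooth positive density. The *heat kernel* $p_t$ of $(\Omega,\mu)$ is the kernel, with respect to $\mu$, of the semigroup $e^{tL}$ of the Neumann form
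$$\mathcal E(u,u)=\int_\Omega|\nabla u|^2d\mu,\qquad \mathcal F=\{u\in H^1_{\rm loc}(\Omega):u,|\nabla u|\in L^2(\mu)\}.$$

### Previous results

Kerkyacharian, Petrushev and Xu [KPX] proved Gaussian bounds for the heat kernels of the classical orthogonal polynomials on the interval, ball and simplex. They viewed these as weighted convex domains, and asked for further settings of this kind. Their upper and lower bounds have different constants in the exponent, so they differ by an exponentially large factor. Call an estimate *sharp* if the same expression appears on both sides. To my knowledge, the best results in the settings considered here are as follows.

* **Compact settings.** Nowak, Sjögren and Szarek [NSS1, NSS2] proved sharp estimates for the interval, ball, simplex and compact symmetric spaces of rank one. Hanrahan [Ha] completed the parameter ranges for the ball and simplex.
* **Dunkl theory.** Graczyk and Sawyer [GrS1, Conjecture 1.1] conjectured a sharp estimate for the invariant kernel of every root system, and proved it in type $A$. The full Dunkl kernel has been estimated sharply in rank one, for $A_2$ [GrS2], and for dihedral groups [AT]. For general groups, Dziubański and Hejna [DH] gave heat kernel bounds with different exponents.
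* **Noncompact Heckman–Opdam theory.** Sharp heat kernel estimates are described as a long-standing open problem in [OC]. For the invariant kernel they are known with one point at the origin [AJ, AO, Sc], and for two arbitrary points in rank one [Pl]. Sharp estimates of spherical functions, uniform in the real spectral parameter, are known in type $A$ and in rank one [GrS3].
* **Dirichlet kernels.** Bounds with different exponents hold in great generality [GS]. Estimates with the exact exponent are available for $C^{1,1}$ convex domains [Se] and for certain Weyl chambers [GrS1, St].

### New results

Below, $n$ is the dimension and $d$ is the geodesic distance. Put
$$\mathcal G_t(x,y)=t^{-n/2}e^{-d(x,y)^2/4t}.$$
Constants depend only on the domain and the weight. Points range over the closure of the domain, except in Theorem E.

**Theorem A (Jacobi weights).** *Let $\Omega=\{\ell_i>0\text{ for all }i\in I\}\ne\emptyset$, with $I$ finite, be one of the following:*

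1. *a bounded polytope in $\mathbb R^n$, with $\ell_i$ affine;*
2. *a cone in $\mathbb R^n$, with $\ell_i$ linear;*
3. *a polytope in $\mathbb S^n$, with $\ell_i$ linear forms spanning $(\mathbb R^{n+1})^*$.*

*Let $k_i$ be any real numbers such that $d\mu=\prod\ell_i^{2k_i}\,d\mathrm{vol}$ is finite on bounded sets. Then*
$$p_t(x,y)\asymp\mathcal G_t(x,y)\prod_{i\in I}\big(t+\ell_i(x)\ell_i(y)\big)^{-k_i}\tag{1}$$
*for $0<t\le1$ in cases 1 and 3, and for all $t>0$ in case 2.*

No symmetry is assumed, and the $\ell_i$ need not define facets. The simplex of [KPX] is the positive orthant of $\mathbb S^n$.

Next let $\Sigma\subset\mathbb R^n$ be a root system with reflection group $W$, positive roots $\Sigma_+$, open positive chamber $\mathcal C$, and $W$-invariant multiplicities $k_\alpha$. Write $\alpha(x)=\alpha\cdot x$. In Theorems B and D, $\Sigma$ is crystallographic, spans $\mathbb R^n$, and may be nonreduced.

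**Theorem B (compact case).** *Give the alcove $\mathcal A=\{0<\alpha<\pi\text{ for all }\alpha\in\Sigma_+\}$ the weight $\prod_{\Sigma_+}(\sin\alpha)^{2k_\alpha}$, assumed integrable. For $0<t\le1$,*
$$p_t(x,y)\asymp\mathcal G_t(x,y)\prod_{\alpha\in\Sigma_+}\Big[\big(t+\alpha(x)\alpha(y)\big)\big(t+(\pi-\alpha(x))(\pi-\alpha(y))\big)\Big]^{-k_\alpha}.$$
*In particular, let $X$ be a simply connected compact symmetric space of any rank, with restricted roots $\Sigma$ and multiplicities $m_\alpha$. For $x\in\overline{\mathcal A}$ and $0<t\le1$, its heat kernel satisfies*
$$K_t(o,\operatorname{Exp}x)\asymp t^{-\dim X/2}e^{-|x|^2/4t}\prod_{\alpha\in\Sigma_+}\big(t+\pi-\alpha(x)\big)^{-m_\alpha/2}.\tag{2}$$

Every pair of points of $X$ is congruent to such a pair, so (2) is global and includes the cut locus. An arbitrary compact symmetric space is covered by some $\mathbb R^m\times X$. Summing the positive estimates over the fibre gives a sharp estimate for it too. For $t\ge1$, all these compact kernels are $\asymp1$.

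**Theorem C (Dunkl kernel).** *Let $\Sigma$ be reduced, not necessarily crystallographic, let $k>0$, and let $E_k$ be the Dunkl kernel. For $x,y\in\overline{\mathcal C}$,*
$$\sum_{g\in W}E_k(x,gy)\asymp e^{x\cdot y}\prod_{\alpha\in\Sigma_+}(1+\alpha(x)\alpha(y))^{-k_\alpha}.\tag{3}$$
*Moreover, for each $g\in W$,*
$$E_k(x,gy)\asymp e^{x\cdot y}\prod_{\alpha\in\Sigma_+}(1+\alpha(x)\alpha(y))^{-k_\alpha}\cdot\max\prod_{j=0}^p\frac1{1+x\cdot(y-g_jy)}.\tag{4}$$
*The maximum is over all chains $g=g_0,\dots,g_p=e$ in which every $g_{j+1}g_j^{-1}$ is a reflection.*

Estimate (3) is the Graczyk–Sawyer conjecture. Roots of multiplicity zero can simply be discarded. Estimate (4) also determines the full Dunkl heat kernel, which is
$$h_t(x,y)=c\,t^{-n/2-\gamma}e^{-(|x|^2+|y|^2)/4t}E_k(x,y/2t),\qquad\gamma=\sum_{\Sigma_+}k_\alpha.\tag{5}$$

**Theorem D (noncompact case).** *Let $k>0$ and give $\mathcal C$ the weight $w_0=\prod_{\Sigma_+}(\sinh\alpha)^{2k_\alpha}$. Put $\rho=\sum_{\Sigma_+}k_\alpha\alpha$. For $\alpha$ in the set $\Sigma_+^0$ of indivisible positive roots, put $\kappa_\alpha=k_\alpha+k_{2\alpha}$, where $k_{2\alpha}=0$ if $2\alpha\notin\Sigma$. For all $t>0$,*
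$$p_t(x,y)\asymp\mathcal G_t(x,y)e^{-|\rho|^2t-\rho\cdot(x+y)}\prod_{\alpha\in\Sigma_+^0}\frac{b_\alpha\,(t+b_\alpha)^{\kappa_\alpha-1}}{(t+\alpha(x)\alpha(y))^{\kappa_\alpha}},\tag{6}$$
*where $b_\alpha=(1+\alpha(x))(1+\alpha(y))$. The Heckman–Opdam spherical functions satisfy, uniformly in $x,\lambda\in\overline{\mathcal C}$,*
$$\varphi_\lambda(x)\asymp e^{(\lambda-\rho)\cdot x}\prod_{\alpha\in\Sigma_+^0}\frac{1+\alpha(x)}{(1+\alpha(\lambda)\alpha(x))^{\kappa_\alpha}}\Big(1+\frac{\alpha(\lambda)\alpha(x)}{1+\alpha(\lambda)}\Big)^{\kappa_\alpha-1}.\tag{7}$$

In particular, (7) holds on every symmetric space of noncompact type.

Finally, let $\Omega\subset\mathbb R^n$ be a bounded convex polytope, and let $F$ range over its nonempty proper faces. Let $\ell_F$ be the sum of the affine functions defining the facets that contain $F$. The tangent cone along $F$ carries a positive homogeneous harmonic function $h_F$ that vanishes on its boundary and is invariant along $F$. Let $\nu_F$ be its degree, and define $k_F$ recursively by $\sum_{F'\supseteq F}k_{F'}=\nu_F$.

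**Theorem E (Dirichlet kernel).** *For $x,y\in\Omega$ and $0<t\le1$,*
$$p^D_t(x,y)\asymp\mathcal G_t(x,y)\prod_F\Big(\frac{\ell_F(x)\ell_F(y)}{t+\ell_F(x)\ell_F(y)}\Big)^{k_F}.$$

For a polygon, $k_F=1$ for an edge and $k_F=\pi/\theta-2$ for a vertex of angle $\theta$.

### Method

All five results follow from Theorem 1 below. We conjugate the heat flow so that it travels along the geodesic from $x$ to $y$, and show that it stays concentrated at the diffusive scale. We then compute its mass, with errors that are summable over all scales.

The conjugation is Davies's [Da], and weighted energy inequalities are classical [Gr]. As in [KPX], the starting point is the theory of Gyrya and Saloff-Coste [GS], where ground state transforms are also used. The differential system used for (4) appears in [RJ], and chains of reflections appear in [DH].

## 2. The general theorem

Let $\Omega=\{z\in\mathbb R^n:\ell_i(z)>0,\ i\in I\}\neq\emptyset$, where $I$ is finite and the $\ell_i$ are affine with unit gradients $n_i$. We consider two cases.

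* **Bounded case.** $\Omega$ is bounded and $0<t\le1$. The metric $\mathsf g$ is either Euclidean, or the round metric pulled back by $z\mapsto(z,1)/\sqrt{1+|z|^2}$.
* **Conic case.** $\Omega$ is a cone, $\mathsf g$ is Euclidean, and $t>0$. The $\ell_i$ need not all be linear.

In both cases geodesics are straight segments. The objects $\mathcal E$, $L$ and $d$ refer to $\mathsf g$. Other lengths and gradients are Euclidean unless marked, and $B(z,r)=\{z'\in\Omega:|z'-z|<r\}$. Put
$$\delta(z)=\min_i\ell_i(z)=\operatorname{dist}(z,\partial\Omega),\qquad |\xi|_z=\max_i\frac{|n_i\cdot\xi|}{\ell_i(z)}.$$
A vector $\xi$ is *tangential at $(z,R)$* if $n_i\cdot\xi=0$ whenever $\ell_i(z)<2R$. For a fixed $a\in(0,1]$, put
$$\|u\|_{z,R}=\sup_{B(z,R)}|u|+R^a\sup_{z'\neq z''\in B(z,R)}\frac{|u(z')-u(z'')|}{|z'-z''|^a}.$$

**Theorem 1.** *Let $d\mu=w\,dz$ with $0<w\in C^\infty(\Omega)$. Assume that:*

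* **(W1)** $w\asymp\prod\ell_i^{2k_i}$ *for some real $k_i$;*
* **(W2)** $\mu$ *is doubling;*
* **(W3)** *for some $a$ and $C$, we have $\|\partial_\xi\log w\|_{z,R}\le C|\xi|/R$ whenever $\xi$ is tangential at $(z,R)$.*

*Then* (1) *holds.*

### Preliminaries

In the bounded case the $n_i$ span $\mathbb R^n$, so (W3) concerns only bounded $R$. In that case the radii in (8) and (S3) below are also understood to be bounded.

By convexity, there is $c_0\in(0,1)$ such that every $B(z,r)$ contains an *interior ball* of radius $c_0r$ on which $\delta\ge c_0r$. On this ball $\ell_i\asymp\ell_i(z)+r$. Hence, given (W1), condition (W2) is equivalent to
$$\mu(B(z,r))\asymp r^n\prod_i(\ell_i(z)+r)^{2k_i}.\tag{8}$$

The domain $\Omega$ is inner uniform, and by (W1) the weight is comparable to a constant on each $B(z,\delta(z)/2)$. Under (W1) and (W2), [GS, Theorem 3.34] therefore shows that $(\mathcal E,\mathcal F)$ is a Harnack-type Dirichlet space on $\overline\Omega$. We use the following standard properties of such spaces [GS, Stu, BM].

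* **(S1)** On each $B=B(z,r)$ we have $\int_B|u-u_B|^2d\mu\le Cr^2\int_B|\nabla u|^2d\mu$, where $u_B$ is the mean.
* **(S2)** The kernel is positive and continuous on $\overline\Omega\times\overline\Omega$, has total mass one, and satisfies
$$p_s(x,z)+s|\partial_sp_s(x,z)|\le C\mu(B(x,\sqrt s))^{-1}e^{-|x-z|^2/Cs}.$$
* **(S3)** Suppose $Lu=h$ weakly in $B=B(z,3R/2)$, with test functions not required to vanish on $\partial\Omega$. Then, for a fixed exponent $a>0$,
$$\|u\|_{z,R}\le C\Big(\frac1{\mu(B)}\int_Bu^2d\mu\Big)^{1/2}+CR^2\sup_B|h|.$$

For $J\subset I$, let $P_J$ be the orthogonal projection onto the span of $\{n_j:j\in J\}$. There are finitely many $J$, so
$$|P_J\xi|\le C\max_{j\in J}|n_j\cdot\xi|.\tag{9}$$
In particular, if $J=\{i:\ell_i(z)<2R\}$, then $\xi-P_J\xi$ is tangential at $(z,R)$, and
$$|P_J\xi|\le C|\xi|_z\max_{j\in J}\ell_j(z),\qquad|\xi-P_J\xi|_z\le C|\xi|_z.\tag{10}$$
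Here and below a maximum over the empty set is zero.

**Lemma 2.** *Assume* (W3). *If $\xi$ is tangential at $(z,R)$, then $\|\partial_\xi\log w\|_{z,R}\le C|\xi|_z$. In particular, $|\partial_\xi\log w(z)|\le C|\xi|_z$ for every $\xi$.*

*Proof.* Number the indices so that $\ell_1(z)\le\dots\le\ell_m(z)$. Write $P_j=P_{\{1,\dots,j\}}$ and $P_0=0$. The vector $\xi_j=(P_j-P_{j-1})\xi$ is tangential at $(z,\ell_j(z)/2)$. It vanishes if $\ell_j(z)<2R$, and $|\xi_j|\le C\ell_j(z)|\xi|_z$ by (9). Apply (W3) to each $\xi_j$ and add, noting that $\|\cdot\|_{z,R}$ increases with $R$.

The remainder $\xi-P_m\xi$ is tangential at every radius, so by (W3) it contributes zero. For the last assertion take $R=\delta(z)/2$. ∎

Suppose $\xi$ is tangential at $(z,R)$, that $u\in C^1(\Omega)$ vanishes outside $B(z,R)$, and that $u,|\nabla u|\in L^1(\mu)$. Then
$$\int\partial_\xi u\,d\mu=-\int u\,\partial_\xi\log w\,d\mu.\tag{11}$$
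This follows from Fubini's theorem: a chord of $\{|z'-z|<2R\}$ parallel to $\xi$ is either contained in $\Omega$ or disjoint from it.

## 3. Proof of Theorem 1

By continuity we may fix $x\ne y$ in $\Omega$. Constants do not depend on $x,y,t$ unless stated otherwise. Call a positive function of $s$ *moderate* if its values at $s$ and $s'$ are comparable whenever $1/2\le s/s'\le2$.

### Step 1. The conjugated flow

Let $d=d(x,y)$, and let $z_s$, $0\le s\le t$, be the constant-speed geodesic from $x$ to $y$. Then $z_s=x+\tau(s)(y-x)$ with $\tau'\asymp1/t$. Write $x_i=\ell_i(x)$ and $y_i=\ell_i(y)$. For $0<s\le3t/4$,
$$\ell_i(z_s)\asymp\lambda_i(s):=x_i+\frac st\,y_i,\qquad|\dot z_s|_{z_s}\le\frac Cs.\tag{12}$$
By (8), the function
$$v(s):=\mu(B(z_s,\sqrt s))\asymp s^{n/2}\prod_i(s+\lambda_i(s)^2)^{k_i}\tag{13}$$
is moderate.

Choose a smooth function $b$ with $|\nabla_{\mathsf g}b|_{\mathsf g}=1$ and $b(z_s)-b(x)=sd/t$. In the Euclidean case take $b$ linear. In the spherical case take the distance from the point where the geodesic, prolonged backwards from $x$, first meets the equator. Since $\overline\Omega$ stays away from the equator, this $b$ is bounded in $C^2(\overline\Omega)$ uniformly in $x,y$. In either case the field $Z=(d/t)\nabla_{\mathsf g}b$ satisfies
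$$Z(z_s)=\dot z_s,\qquad|Z(z)-Z(z')|\le\frac\Lambda t|z-z'|\tag{14}$$
with a fixed constant $\Lambda$.

Define
$$f_s(z)=p_s(x,z)\exp\Big(\frac d{2t}(b(z)-b(x))-\frac{d^2s}{4t^2}\Big).$$
Define $\tilde f_s$ in the same way, with $y$ and $-b$ in place of $x$ and $b$. The semigroup law gives
$$p_t(x,y)\,e^{d^2/4t}=\int f_{t/2}\,\tilde f_{t/2}\,d\mu.\tag{15}$$
Since $|\nabla_{\mathsf g}b|_{\mathsf g}=1$, the weak heat equation becomes
$$\int\eta\,\partial_sf\,d\mu=-\mathcal E(f,\eta)+\frac12\int(fZ\eta-\eta Zf)\,d\mu.\tag{16}$$
Inside $\Omega$ this reads
$$\partial_sf=Lf-Zf-\tfrac12(\operatorname{div}Z+Z\log w)f.\tag{17}$$

By (S2) and Caccioppoli's inequality, $f$, $\partial_sf$ and $|\nabla f|$ remain in $L^2(\mu)$ after multiplication by any $e^{C|z|}$, locally uniformly in $s>0$. Using cutoffs, we may therefore take $\eta=1$ in (16), or $\eta=fe^{2\phi}$ with $\phi$ Lipschitz.

### Step 2. A Harnack inequality along the geodesic

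For $H\ge H_0:=1/c_0$, let
$$G_H(s)=\{z\in\Omega:\ |z-z_s|\le H\sqrt s,\ \ \delta(z)\ge\sqrt s/H\}.$$
The set $G_{H_0}(s)$ contains an interior ball of $B(z_s,\sqrt s)$, so its measure is $\asymp v(s)$.

**Lemma 3.** *If $s_2\le3t/4$ and $3/2\le s_2/s_1\le9/4$, then $\sup_{G_H(s_1)}f_{s_1}\le C_H\inf_{G_H(s_2)}f_{s_2}$.*

*Proof.* In this proof constants may depend on $H$. Take $\zeta_j\in G_H(s_j)$ for $j=1,2$. For $s\in[s_1,s_2]$ write $z_s=(1-\sigma(s))z_{s_1}+\sigma(s)z_{s_2}$, and set $\zeta(s)=(1-\sigma(s))\zeta_1+\sigma(s)\zeta_2$. Since $\delta$ is concave and $|\sigma'|\le C/s_1$,
$$\delta(\zeta(s))\ge c\sqrt{s_1},\qquad|\zeta(s)-z_s|\le C\sqrt{s_1},\qquad|\dot\zeta(s)-\dot z_s|\le C/\sqrt{s_1}.$$

Extend the path to $[(1-\varepsilon)s_1,s_1]$ by $\zeta(s)=\zeta_1+z_s-z_{s_1}$. On that interval (12) gives
$$|\ell_i(\zeta(s))-\ell_i(\zeta_1)|\le C\varepsilon\,\ell_i(z_{s_1})\le C\varepsilon\,\ell_i(\zeta_1).$$
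So the three bounds persist if $\varepsilon=\varepsilon(H)$ is small.

In the tube $|z-\zeta(s)|<c\sqrt{s_1}/2$ we have $\delta(z)\ge c\sqrt{s_1}/2$ and $\ell_i(z_s)\le C\ell_i(z)$. Lemma 2, (12) and (14) give, in this tube,
$$|\nabla\log w|+|Z-\dot\zeta|\le C/\sqrt{s_1},\qquad|Z\log w|+|\operatorname{div}Z|\le C/s_1.$$
By (17), the function $(s,\omega)\mapsto f_s(\zeta(s)+\omega)$ is thus a positive solution of a uniformly parabolic divergence-form equation in a cylinder. After parabolic rescaling by $s_1$, its coefficients are bounded by a constant. The interior Harnack inequality [AS] gives $f_{s_1}(\zeta_1)\le Cf_{s_2}(\zeta_2)$. ∎

Put $m(s)=\inf_{G_{H_0}(s)}f_s$. Apply Lemma 3 once with $H$, and then repeatedly with $H_0$. Together with (13), this gives for $0<s'\le s\le t/2$
$$\sup_{G_H(s')}f_{s'}\le C_H(s/s')^{K_0}m(3s/2),\qquad v(s')\le C(s/s')^{K_0}v(s).\tag{18}$$
It is essential that $K_0$ does not depend on $H$.

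### Step 3. Concentration

Set
$$\phi=e^{-\Lambda s/t}\frac{|z-z_s|}{\sqrt s},\qquad U=f_se^\phi,$$
$$N(s)=\int U^2d\mu,\qquad D(s)=\mathcal E(U,U),\qquad M(s)=\int f_s\,d\mu.$$

**Lemma 4.** *On $(0,t/2]$ the functions $N$ and $M$ are moderate, and*
$$M\asymp vm\asymp(vN)^{1/2},\qquad\int_{s/2}^sD(s')\,ds'\le CN(s).$$

*Proof.* Taking $\eta=fe^{2\phi}$ in (16) gives
$$\tfrac12N'=-D+\int U^2\big(|\nabla_{\mathsf g}\phi|_{\mathsf g}^2+(\partial_s+Z)\phi\big)\,d\mu.$$
By (14), $(\partial_s+Z)\phi\le-\phi/2s$. Hence
$$sN'+2sD+\int\phi\,U^2d\mu\le C_1N.\tag{19}$$

Cover $\Omega$ by balls of radius $r$ with bounded overlap. On each ball, compare $U$ with its mean on the interior ball, using (S1) and doubling. Summing gives
$$N\le Cr^2D+C\int_{\{\delta\ge c_0r\}}U^2d\mu.$$
Take $r=\sqrt s/(c_0H)$. Since $\phi\ge e^{-\Lambda}H$ where $|z-z_s|>H\sqrt s$, we obtain
$$N\le\frac CH\Big(2sD+\int\phi\,U^2d\mu\Big)+C_H\int_{G_H(s)}f_s^2\,d\mu.$$
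Fix $K>n+3K_0$, and then fix $H$ so large that this inequality and (19) give
$$sN'+KN\le C\int_{G_H(s)}f_s^2\,d\mu.$$

For fixed $x,y,t$, (S2) gives $N(s)=O(s^{-n})$ as $s\to0$. So we may multiply by $s^{K-1}$ and integrate from $0$. By (18),
$$N(s)\le Cv(s)\,m(3s/2)^2\qquad(s\le t/2).\tag{20}$$

On the other hand, $vm^2\le CN$ on $(0,3t/4]$ by the definition of $m$. Thus $N(s)\le CN(3s/2)$. Also $s^{-C_1}N(s)$ is nonincreasing by (19). These two facts show that $N$ is moderate. Applying (20) at $2s/3$ now gives $N\asymp vm^2$.

Doubling gives $\int e^{-2\phi}d\mu\le Cv$. Therefore $c\,vm\le M\le C(vN)^{1/2}$, which proves the comparisons. The bound for $D$ follows by integrating (19) over $[s/2,s]$. ∎

### Step 4. The mass

**Lemma 5.** *For $0<s\le t/2$,*
$$M(s)\asymp Q(s):=\prod_i\Big(\frac{s+\lambda_i(s)^2}{s+x_i\lambda_i(s)}\Big)^{k_i}.$$

*Proof.* Put
$$\theta_i(s)=\frac{\lambda_i(s)}{\sqrt s},\qquad\epsilon(s)=(s/t)^a+\sum_i\min(\theta_i,\theta_i^{-1})^a.$$
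The function $\epsilon$ is moderate. Each $\theta_i$ is comparable to the larger of $x_is^{-1/2}$ and $(y_i/t)s^{1/2}$. The integral $\int_0^\infty\min(cs^{1/2},c^{-1}s^{-1/2})^a\,ds/s$ is finite and independent of $c>0$. Therefore $\int_0^{t/2}\epsilon\,ds/s\le C$. Summing over dyadic intervals and using Lemma 4, we obtain
$$\int_0^{t/2}\epsilon(s)\Big(1+\frac{sD(s)}{N(s)}\Big)\frac{ds}s\le C.\tag{21}$$

Fix a large constant $A$. Each equation $\theta_i=1$ or $\theta_i=A$ has at most two solutions. These solutions divide $(0,t/2]$ into at most $4|I|+1$ intervals. Since $M(0+)=Q(0+)=1$, it suffices to show that $M/Q$ changes by a bounded factor on each interval.

If $1<\theta_i<A$ on an interval for some $i$, then $\epsilon\ge A^{-a}$ there. By (21) the interval has bounded logarithmic length. The claim then follows because $M$ and $Q$ are moderate.

On any other interval there is a fixed set $J$ such that $\theta_j\le1$ for $j\in J$ and $\theta_i\ge A$ for $i\notin J$. Let $s_0$ be its left endpoint, and put
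$$V=\dot z_s,\qquad\xi=V-P_JV,\qquad\zeta_s=z_s-P_J(z_s-z_{s_0}).$$
Then $\dot\zeta_s=\xi$, and $|\zeta_s-z_s|\le C\sqrt s$ by (9), with $C$ independent of $A$. For $j\in J$, $\ell_j(\zeta_s)$ is a positive constant. For $i\notin J$, $\ell_i(\zeta_s)\asymp\lambda_i(s)$ if $A$ is large. In particular $\zeta_s\in\Omega$.

Let $\beta=\frac d{ds}\log w(\zeta_s)=\partial_\xi\log w(\zeta_s)$. We claim that
$$\big|M'-\tfrac12\beta M\big|\le\frac{C\epsilon}s\Big(1+\frac{sD}N\Big)M.\tag{22}$$

To prove this, fix $s$ and put
$$\varrho=\frac{|z-z_s|}{\sqrt s},\qquad\mathcal I=\int(f+\sqrt s\,|\nabla f|)(1+\varrho)^2d\mu.$$
Cauchy–Schwarz, doubling and Lemma 4 give
$$\mathcal I\le C\big(v(N+sD)\big)^{1/2}\le CM(1+sD/N).$$
So it suffices to bound each error by $C\epsilon\,\mathcal I/s$. By (16) with $\eta=1$, and by (14),
$$M'=-\tfrac12\int\partial_Vf\,d\mu+O(\mathcal I/t),$$
and this error is acceptable.

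Let
$$R_0=\tfrac12\min\Big(\frac{At}{\sqrt s},\ \min_{i\notin J}\ell_i(z_s)\Big),\qquad R_l=2^lR_0.$$
For large $A$ we have $R_0\ge\sqrt s$, $\zeta_s\in B(z_s,R_0)$, and $J=\{i:\ell_i(z_s)<2R_0\}$. Also $(\sqrt s/R_0)^a\le C\epsilon$.

Take a smooth partition of unity $(\chi_l)_{l\ge0}$ with $|\nabla\chi_l|\le C/R_l$. Choose it with $\chi_0$ supported in $|z-z_s|<R_0$, and $\chi_l$ supported in $R_l/4\le|z-z_s|<R_l$ for $l\ge1$.

*The terms $l\ge1$.* Split $V$ by (10) at $(z_s,R_l)$. By (12), the projected part has length at most $CR_l/s$. For the tangential part use (11) and Lemma 2. This gives
$$\Big|\int\partial_V(f\chi_l)\,d\mu\Big|\le\frac Cs\int_{\operatorname{supp}\chi_l}(R_l|\nabla f|+f)\,d\mu.$$
The supports have bounded overlap, and on them $R_l\le4\varrho\sqrt s$ and $\varrho\ge R_0/(2\sqrt s)$. The sum over $l\ge1$ is therefore at most $C(\sqrt s/R_0)\,\mathcal I/s$.

*The term $l=0$.* By (10) and (12), $|P_JV|\le Cs^{-1/2}\max_{j\in J}\theta_j$. Hence
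$$\Big|\int\partial_{P_JV}(f\chi_0)\,d\mu\Big|\le C\epsilon\,\mathcal I/s.$$
By (11),
$$-\int\partial_\xi(f\chi_0)\,d\mu=\beta M-\beta\int f(1-\chi_0)\,d\mu+\int f\chi_0\,(\partial_\xi\log w-\beta)\,d\mu.$$
Lemma 2 gives $|\beta|\le C/s$ and, on $B(z_s,R_0)$,
$$|\partial_\xi\log w-\beta|\le\frac Cs\Big(\frac{(1+\varrho)\sqrt s}{R_0}\Big)^a.$$
So the last two terms are $O(\epsilon\,\mathcal I/s)$. This proves (22).

By (21) and (22), the quotient $M(s)/w(\zeta_s)^{1/2}$ changes by a bounded factor on the interval. By (W1), so does $M(s)/\prod_{i\notin J}\lambda_i(s)^{k_i}$.

It remains to check the same for $Q$. The fractions in $Q$ with $i\in J$ are $\asymp1$. For $i\notin J$ the fraction is comparable to $\lambda_i/(x_i+s/\lambda_i)$. If $sy_i/t\le x_i$, this denominator is $\asymp x_i$, because $s/\lambda_i\le\lambda_i\le2x_i$. If $sy_i/t\ge x_i$, it is $\asymp x_i+t/y_i$. The denominator is thus continuous, and comparable to a constant on each of at most two subintervals. Hence it changes by a bounded factor. ∎

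### Step 5. Conclusion

Lemmas 4 and 5 also apply to $\tilde f$. At time $t/2$ the two flows have the same centre, and hence the same $v$ and $G_{H_0}$. At that time,
$$c\,v\,m\tilde m\le\int f\tilde f\,d\mu\le(N\tilde N)^{1/2}.$$
Both ends are comparable to $M\tilde M/v$. By (13), (15) and Lemma 5,
$$p_t(x,y)\,e^{d^2/4t}\asymp t^{-n/2}\prod_i\Big(\frac{t+(x_i+y_i)^2}{(t+x_i(x_i+y_i))(t+y_i(x_i+y_i))}\Big)^{k_i}.$$
If $x_i\le y_i$, the second factor of the denominator is comparable to the numerator, and the first to $t+x_iy_i$. The case $y_i\le x_i$ is symmetric. This proves Theorem 1. ∎

## 4. Proofs of Theorems A and B

**Lemma 6.** *Suppose $\Omega$ is bounded, or all $\ell_i$ are linear. If* (W1) *holds and $\mu$ is finite on bounded sets, then* (W2) *holds.*

*Proof.* The interior ball gives the lower bound in (8). For the upper bound fix a large $A$. By the pigeonhole principle there is $R\in[r,A^{|I|}r]$ such that no $\ell_i(z)$ lies in $(R,AR]$. Let $J=\{j:\ell_j(z)\le R\}$.

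The equations $\ell_j=0$, $j\in J$, have a common solution. This is clear for linear forms. In the bounded case we may assume $r$ small, and an inconsistent system satisfies $\max_j|\ell_j|\ge c$ everywhere.

By (9) there is a solution $z'$ with $|z-z'|\le C_0R$. If $A\ge4(C_0+1)$, then $\ell_i\asymp\ell_i(z)$ for $i\notin J$ on the Euclidean ball of radius $(C_0+1)R$ about $z'$. This ball contains $B(z,r)$, and in it $\Omega$ coincides with the cone $\{\ell_j>0,\ j\in J\}$. The function $\prod_J\ell_j^{2k_j}$ is homogeneous about $z'$ and integrable near $z'$. Hence
$$\mu(B(z,r))\le C_J\,R^{\,n+2\sum_Jk_j}\prod_{i\notin J}\ell_i(z)^{2k_i},$$
which is the upper bound in (8). ∎

**Proof of Theorem A.** Normalizing the $\ell_i$ only changes constants. If $w=\prod\ell_i^{2k_i}$ and $\xi$ is tangential at $(z,R)$, then
$$\partial_\xi\log w=\sum_{\ell_i(z)\ge2R}\frac{2k_i\,n_i\cdot\xi}{\ell_i}.$$
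These $\ell_i$ are at least $R$ on $B(z,R)$, so (W3) holds. In the bounded case, (W3) survives multiplication of $w$ by a positive function in $C^\infty(\overline\Omega)$.

Lemma 6 and Theorem 1 now give cases 1 and 2. In case 3, $\overline\Omega$ lies in the open hemisphere $\{\sum\ell_i>0\}$. Under central projection, each $\ell_i$ becomes an affine function times a smooth positive factor, and the volume density is smooth and positive. So Theorem 1 applies again. ∎

The next lemma identifies our Neumann kernels with the kernels defined spectrally. It plays the role of Green's formula in [KPX].

**Lemma 7.** *Let $\mu$ be finite on bounded sets, and let $\eta\in\mathcal F$ have compact support in $\overline\Omega$. Let $u$ be smooth near this support, with $Lu$ bounded on it. Suppose $u$ is invariant under reflection in every facet that meets the support. Then $\mathcal E(u,\eta)=-\int\eta\,Lu\,d\mu$.*

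*Proof.* Let $\chi_\varepsilon=\prod_j\chi(\ell_j/\varepsilon)$, the product being over those facets, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The identity holds for $\eta\chi_\varepsilon$. Invariance gives $\langle\nabla u,\nabla\ell_j\rangle_{\mathsf g}=O(\ell_j)$. So the term containing $\nabla\chi_\varepsilon$ is at most $C\int_{\{\delta\le2\varepsilon\}}|\eta|\,d\mu$, which tends to zero. ∎

**Proof of Theorem B.** The function $\sin r/(r(\pi-r))$ is smooth and positive on $[0,\pi]$. So Theorem 1 applies as above, with the affine functions $\alpha$ and $\pi-\alpha$. This gives the first estimate.

Now write $X=\mathsf U/\mathsf K$ and take $k_\alpha=m_\alpha/2$. We use three standard facts [He1, Ch. VII; He2, Ch. I–II]. The orbit space of $\mathsf K$ is $\overline{\mathcal A}$. The Riemannian volume projects to a multiple of $\mu$. The radial part of the Laplacian is $L$.

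The $\mathsf K$-invariant eigenfunctions therefore give a complete orthogonal system in $L^2(\mu)$. They are smooth and invariant under reflection in the walls, so by Lemma 7 they are eigenfunctions of the Neumann generator. Comparing eigenfunction expansions gives $K_t(o,\operatorname{Exp}x)=c\,p_t(0,x)$. Since $\dim X=n+\sum_{\Sigma_+}m_\alpha$, (2) follows. ∎

In the same way, for $k\ge0$ Lemma 7 identifies $p_t$ with the heat kernel of the Heckman–Opdam Jacobi polynomials [HS]. These are algebraic polynomials in the fundamental characters. Theorem B thus supplies, in every dimension and with sharp bounds, further settings of the kind sought in [KPX].

## 5. Proof of Theorem C

We use the positivity of $E_k$ on real arguments, formula (5), and the fact that the Dunkl heat semigroup preserves Schwartz functions [Ro].

On $W$-invariant Schwartz functions, the Dunkl Laplacian equals the operator $L$ of the weight $\prod\alpha^{2k_\alpha}$ on $\mathcal C$. By Lemma 7 these functions lie in the domain of the Neumann generator. The two semigroups therefore agree on them, so $p_t(x,y)=\sum_gh_t(x,gy)$. Theorem A at $t=1/2$ gives (3).

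To prove (4), fix $x,y\in\overline{\mathcal C}$ and put
$$D_g=x\cdot(y-gy),\qquad u_g(r)=e^{-rx\cdot y}E_k(rx,gy),\qquad S=\sum_gu_g.$$
By (3), $S$ is moderate. Call $g$ and $s_\alpha g$ *adjacent*, where $s_\alpha$ is any reflection.

If $g\ne e$, choose a simple root $\alpha$ with $g^{-1}\alpha<0$. Then $s_\alpha g$ is shorter than $g$, and
$$D_{s_\alpha g}-D_g=2\alpha(x)\alpha(gy)/|\alpha|^2\le0.$$
So every $g$ has a *descending chain* to $e$, of at most $q=|\Sigma_+|$ steps, along which $D$ does not increase. In particular $D_g\ge D_e=0$.

The defining equation of $E_k$, taken in the direction $x$, reads
$$ru_g'+(\gamma+rD_g)u_g=\sum_{\alpha\in\Sigma_+}k_\alpha u_{s_\alpha g}.$$
Thus $r^\gamma e^{rD_g}u_g$ is increasing. Integrating over $[r/2,r]$ gives
$$u_g(r)\le\frac C{1+rD_g}\ \max_h\ \sup_{[r/2,r]}u_h,\tag{23}$$
where $h$ ranges over $g$ and the elements adjacent to it. It also gives, for every $h$ adjacent to $g$,
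$$u_g(r)\ge\frac c{1+rD_g}\ \inf_{[r/2,r]}u_h.\tag{24}$$

*Upper bound.* Iterate (23) $T=|W|+q$ times. We obtain
$$u_g(1)\le CS(1)\prod_{j=1}^T(1+D_{h_j})^{-1}$$
for some walk $h_1=g,h_2,\dots,h_T$ whose consecutive entries are equal or adjacent.

Let $h$ be an entry with smallest $D$. Erasing loops gives a chain from $g$ to $h$ that uses at most $|W|$ entries. Append a descending chain from $h$. It adds at most $q$ elements, each with $D\le D_h$. At least $q$ entries of the walk are unused, each with $D\ge D_h$. So the product over the walk is at most the product over this chain.

*Lower bound.* Given $r$, choose $h$ with $u_h(r)\ge S(r)/|W|$. By (23), $rD_h\le C$. The monotonicity above then gives $u_h\ge cS(r)$ on $[r,2^qr]$. Applying (24) along a descending chain from $h$ gives $u_e(2^qr)\ge cS(r)$.

Since $S$ is moderate, $u_e\ge cS$ everywhere. Now apply (24) along a maximizing chain in (4), starting from $e$. This chain can be taken without repetitions, so the constant is uniform. ∎

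## 6. Proof of Theorem D

Let $L_0$ be the operator of the weight $w_0$. By [Sc, §§3.1–3.2], for $\lambda\in\overline{\mathcal C}$ the function $\varphi_\lambda$ is smooth, positive and $W$-invariant. It satisfies $\varphi_\lambda(0)=1$ and $L_0\varphi_\lambda=(|\lambda|^2-|\rho|^2)\varphi_\lambda$, and on $\overline{\mathcal C}$,
$$|\nabla\varphi_\lambda|\le(|\lambda|+|\rho|)\varphi_\lambda,\qquad\varphi_\lambda\le e^{\lambda\cdot x}\varphi_0,\qquad\varphi_0\asymp e^{-\rho\cdot x}\prod_{\Sigma_+^0}(1+\alpha).\tag{25}$$
The argument of Section 5, with the Schwartz space of [Sc], identifies $p_t$ with the invariant Heckman–Opdam heat kernel.

Put $w=w_0\varphi_0^2$. From now on $\mu$, $L$ and $p^w_t$ refer to $w$. Since $\nabla\log\varphi_0$ is bounded, multiplication by $\varphi_0$ identifies the two form domains. By Lemma 7 it shifts the form by $|\rho|^2$. Hence
$$p_t(x,y)=e^{-|\rho|^2t}\varphi_0(x)\varphi_0(y)\,p_t^w(x,y).\tag{26}$$

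By (25),
$$w\asymp\prod_{\Sigma_+^0}\omega_\alpha(\alpha),\qquad\omega_\alpha(r)=r^{2\kappa_\alpha}(1+r)^{2-2\kappa_\alpha}.$$
This is (W1), with exponent $\kappa_\alpha$ for $\alpha$ and exponent $1-\kappa_\alpha$ for $1+\alpha$. Each $\omega_\alpha$ is increasing and doubling, so (8) and (W2) hold.

To check (W3), let $\xi$ be a unit vector tangential at $(z,R)$, and let $B=B(z,3R/2)$. Write $\partial_\xi\log w=\psi+2u$, where
$$\psi=\sum_{\Sigma_+}2k_\alpha\,\alpha(\xi)(\coth\alpha-1),\qquad u=\partial_\xi\log\varphi_0+\rho\cdot\xi.$$
Only roots with $\alpha\ge cR$ on $B$ occur in $\psi$. So on $B$ we have $|\psi|\le C/R$ and $|\nabla\psi|\le C\sinh^{-2}(cR)$. In particular $\|\psi\|_{z,R}\le C/R$.

Differentiating the equation for $\varphi_0$ gives
$$Lu=-\nabla\psi\cdot\nabla\log\varphi_0=O(R^{-3})\quad\text{on }B.$$
The function $u$ is invariant under reflection in every wall meeting $\overline B$. By Lemma 7 the equation therefore holds weakly up to $\partial\mathcal C$. By (S3), it remains to prove
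$$\int_Bu^2d\mu\le CR^{-2}\mu(B).\tag{27}$$
For $R\le1$ this holds because $u$ is bounded.

For $R>1$, consider $\Phi=\sqrt w$. Where $\delta\ge1$ it satisfies
$$\Delta\Phi=\Big(\frac{\Delta\sqrt{w_0}}{\sqrt{w_0}}-|\rho|^2\Big)\Phi=O(e^{-c\delta})\,\Phi.$$
It is also comparable to a constant on each $B(z',\delta(z')/2)$. The interior gradient estimate gives $|\nabla\log\Phi|\le C/\delta$ where $\delta\ge2$. Since $u=\partial_\xi\log\Phi-\psi/2$ and $u$ is bounded,
$$u^2\le C(1+\delta)^{-2}\le C\sum_{\Sigma_+^0}(1+\alpha)^{-2}.$$
Now $\omega_\alpha(r)\le(1+r)^2$, so (8) gives
$$\int_B(1+\alpha)^{-2}d\mu\le\frac{C\mu(B)}{\omega_\alpha(\alpha(z)+R)}\le CR^{-2}\mu(B).$$
This proves (27). Theorem 1, (25) and (26) now give (6).

To prove (7), fix $x$ and $\lambda$. We have
$$\varphi_\lambda(x)=e^{-t(|\lambda|^2-|\rho|^2)}\int_{\mathcal C}p_t(x,y)\varphi_\lambda(y)w_0(y)\,dy.$$
Indeed, the right side has zero $t$-derivative by Lemma 7, with cutoffs justified by Gaussian decay, and it tends to $\varphi_\lambda(x)$ as $t\to0$.

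For $t\ge1$, (6) and (25) bound the integrand, including the prefactor, by
$$C_{x,\lambda}(t+|y|)^Ce^{-|y-x-2t\lambda|^2/4t}.$$
So the region $|y-2t\lambda|>t^{2/3}$ contributes $o(1)$ as $t\to\infty$. The same holds with $x=0$, where the total is $1$.

On the remaining region, $y/2t\to\lambda$ uniformly. There, for large $t$, (6) shows that $p_t(x,y)/p_t(0,y)$ is comparable to the right side of (7), with constants independent of $x$ and $\lambda$. Letting $t\to\infty$ proves (7). ∎

## 7. Proof of Theorem E

Let $\varphi>0$ be the first Dirichlet eigenfunction, with eigenvalue $\lambda_1$, and put $w=\varphi^2$. The ground state identity identifies $\varphi^{-1}H_0^1(\Omega)$ with the closure of $C_c^\infty(\Omega)$ in $\mathcal F$.

This closure is all of $\mathcal F$. Indeed, bounded functions are dense in $\mathcal F$. For bounded $u\in\mathcal F$ we have $u\varphi\in H^1$ and $|u\varphi|\le C\varphi$, so $u\varphi\in H_0^1$. Consequently
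$$p_t^D(x,y)=e^{-\lambda_1t}\varphi(x)\varphi(y)\,p_t^w(x,y).\tag{28}$$

We use the boundary Harnack principle [JK]. It states that two positive harmonic functions vanishing on an open piece of a Lipschitz boundary are comparable near each point of that piece.

We claim that
$$h_F\asymp\prod_{F'\supseteq F}\ell_{F'}^{k_{F'}}$$
on the tangent cone along $F$. This is clear for facets, and we use induction on the codimension. Both sides are invariant along $F$ and homogeneous of degree $\nu_F$. So it suffices to compare them on the compact unit cross-section orthogonal to $F$.

Near a boundary point of this section, the cone coincides with the tangent cone of a face $F_1\supsetneq F$. There $h_F\asymp h_{F_1}$, and the factors with $F'\not\supseteq F_1$ are $\asymp1$. The induction hypothesis proves the claim.

The function $e^{\sqrt{\lambda_1}\,r}\varphi(z)$ is harmonic on $\Omega\times\mathbb R$. The same principle therefore gives $\varphi\asymp h_F$ near each relative interior point of $F$. By compactness,
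$$\varphi\asymp\prod_F\ell_F^{k_F}.\tag{29}$$
This gives (W1), and Lemma 6 gives (W2).

For (W3), let $\xi$ be a unit vector tangential at $(z,R)$. Within distance $2R$ of $z$, the domain is invariant in the direction $\xi$. So the difference quotients of $\varphi$ in this direction solve the eigenvalue equation and vanish on that part of $\partial\Omega$. By Caccioppoli's inequality they are locally bounded in $H^1$ up to the boundary. Hence $\partial_\xi\varphi$ has the same properties.

By the ground state identity, $u=\partial_\xi\varphi/\varphi$ solves $Lu=0$ weakly in $B(z,3R/2)$, up to $\partial\Omega$. Since $R$ is bounded, Caccioppoli's inequality also gives
$$\int_{B(z,3R/2)}u^2d\mu\le\int_{B(z,3R/2)}|\nabla\varphi|^2dz\le CR^{-2}\mu(B(z,2R)).$$
Doubling and (S3) give $\|u\|_{z,R}\le C/R$, which is (W3). Theorem 1, (28) and (29) complete the proof. ∎
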